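# Locally Optimal Algorithms for the Minimum of a Multivariate Convex Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum and the minimizer of a univariate convex function observed in Gaussian noise can be estimated, at every single function, essentially as well as if only one alternative had to be ruled out. This is shown here to persist in every dimension, without smoothness, without additivity, and without logarithmic loss. The same holds for point values and for the size of confidence sets. The estimators of the minimum and of point values are suprema of infima of affine functionals of the data. They come from a Hahn–Banach argument applied to pairs of convex classes indexed by ellipsoids. The results cover the white noise model in full, and regression with a random design down to the sampling resolution.

## 1 Introduction

Let $\Omega\subset\mathbb R^d$ be a convex body and let $\mathcal F$ be the set of continuous convex functions on $\Omega$. An unknown $f\in\mathcal F$ is observed through
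$$
Y(\phi)=\int_\Omega \phi f\,d\mu+\varepsilon W(\phi),\qquad \phi\in L_2(\mu).
$$
The finite measure $\mu$ and the level $\varepsilon>0$ are known, and $W$ is the centered Gaussian process whose covariance is the inner product of $L_2(\mu)$. Lebesgue measure gives the white noise model, while discrete measures give regression models. The quantity of interest $\gamma(f)$ is the minimum $M(f)$, the minimizer $Z(f)$, or the value $f(x)$ at an interior point.

A worst case over all of $\mathcal F$ does not distinguish easy functions from hard ones. Cai and Low [6] therefore proposed a benchmark attached to each function, namely
$$
r_\flat(\gamma,f):=\sup_{g\in\mathcal F}\ \inf_{\widehat\gamma}\ \max_{h\in\{f,g\}}\ \mathbb E_h\|\widehat\gamma-\gamma(h)\|.
$$
For $\gamma=Z$, both functions are required to have a unique minimizer, and any norm on $\mathbb R^d$ may be used. The estimator inside the benchmark is told that the truth is $f$ or $g$. The problem is whether one estimator, told nothing, has risk at most a constant times $r_\flat(\gamma,f)$ for all $f$ simultaneously.

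When $d=1$, the answer is yes. This is due to Cai and Low [6] and Cai, Low, and Xia [7] for point values and their confidence intervals, and to Cai, Chen, and Zhu [4] for the minimum and the minimizer. Chen [8] extended the latter work to additive functions of several variables. For general multivariate convex functions, the problem appears to have remained open. The related results known there are of another kind: multiscale confidence bands, which carry logarithmic factors ([9], following [11]), and worst-case recovery from exact samples [2]. The new difficulty is that a sublevel set has an unknown shape and orientation, and not just a length and a position.

This article gives a positive answer in every dimension. With $|\cdot|$ denoting volume, define the sublevel sets, a critical height $\rho_f$, and a critical body $K_f$ by
$$
K_f(a):=\{y: f(y)\le \min f+a\},\qquad \rho_f^2\,|K_f(\rho_f)|=\varepsilon^2,\qquad K_f:=K_f(\rho_f).
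$$
In the white noise model, Theorem 8 provides estimators such that, for every $f\in\mathcal F$ (with a unique minimizer in the second case),
$$
\mathbb E_f|\widehat M-M(f)|\le C\rho_f\le C'r_\flat(M,f),\qquad
\mathbb E_f\|\widehat Z-Z(f)\|\le C\operatorname{diam}K_f\le C'r_\flat(Z,f).
$$
The same theorem covers point values, and Corollary 9 covers confidence sets. Throughout, $C,C',c$ denote positive constants that depend only on $d$ and may change from line to line. No attempt is made to optimize them. The equispaced design, which [4] treats for $d=1$, is not settled here.

The method is taken from Foucart [12, Lemma 2 and Theorem 3], who showed that a worst-case two-point bound is attained by a supremum of infima of affine functionals. For each pair of indices, Hahn–Banach supplies an affine functional of the data obeying two one-sided inequalities, and the sup-inf of these functionals is then trapped near the target. Here the indices label convex subclasses of $\mathcal F$. Each affine functional receives a margin that grows with the distance between its two subclasses, and these margins absorb the noise.

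Several other ingredients have precedents. Affine estimators built from two-point moduli go back to Donoho [10] and, between two classes, to Cai and Low [5]. Juditsky and Nemirovski [13] combine pairwise affine estimators over finite unions of convex sets, at a cost logarithmic in the number of sets. Replacing a global count by a local one is the principle behind the testing approach of Le Cam and Birgé [1]. Lower bounds obtained by filling the bottom of a convex function appear in [4].

Section 2 proves the general results, first for abstract convex pieces and then for convex functions. Section 3 turns to their realization, first as convex programs and then in two statistical models.

## 2 Locally Optimal Estimation from Convex Pieces

This section begins with an estimator for a countable union of convex sets, whose accuracy adapts to the set containing the unknown. It then shows that $\mathcal F$ is such a union, with the right geometry. It ends with the matching lower bounds.

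### 2.1 The supremum-infimum of affine statistics

Let $F$ be a vector space, $H$ a real Hilbert space, and $\Lambda:F\to H$ a linear map. The data are $Y(\phi)=\langle\phi,\Lambda f\rangle+\varepsilon W(\phi)$ for $\phi\in H$. Given countably many nonempty convex sets $\mathcal K_i\subset F$, $i\in I$, put
$$
t(f,g):=\frac{\|\Lambda(f-g)\|}{\varepsilon},\qquad t_{ij}:=\inf_{f\in\mathcal K_i,\ g\in\mathcal K_j}t(f,g).
$$
The standing assumption is that each piece has few close neighbors, in the sense that
$$
S:=\sup_{i\in I}\sum_{j\in I}e^{-t_{ij}^2/32}<\infty. \tag{1}
$$
The role of [12, Lemma 2] is played by the following standard form of the Hahn–Banach theorem.

**Lemma 1.** Let $\psi$ be a concave function on a nonempty convex subset $\mathcal C$ of a vector space, let $L$ be a linear map from this space to $H$, and let $r>0$. If $\psi(h)\le r\|Lh\|$ on $\mathcal C$, then there is $\phi\in H$ with $\|\phi\|\le r$ and $\psi(h)\le\langle\phi,Lh\rangle$ on $\mathcal C$.

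*Proof.* In $H\times\mathbb R$, the convex set $\{(Lh,s):h\in\mathcal C,\ s\le\psi(h)\}$ does not meet the open convex cone $\{(y,s):s>r\|y\|\}$. Hence some continuous linear functional is positive on the cone and nonpositive on the set. Being positive at $(0,1)$, it can be normalized as $(y,s)\mapsto s-\langle\phi,y\rangle$. Its sign on the cone gives $\|\phi\|\le r$, and its sign on the set gives the other claim. ∎

**Theorem 2.** Assume (1). Let $\gamma$ be a real functional on $\bigcup_i\mathcal K_i$. Suppose that there are linear functionals $\gamma_i$, scales $\sigma_i>0$, and $\beta>0$ such that, for all $f\in\mathcal K_i$ and $g\in\mathcal K_j$,
$$
|\gamma(f)-\gamma_i(f)|\le\sigma_i,\qquad |\gamma(f)-\gamma(g)|\le\beta\min\{\sigma_i,\sigma_j\}\,(1+t(f,g)). \tag{2}
$$
Then there is an estimator of the form
$$
\widehat\gamma=\sup_{i\in I}\ \inf_{j\in I}\ \big(c_{ij}+Y(\phi_{ij})\big)
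$$
such that, for all $k\in I$, $f\in\mathcal K_k$, and $u\ge0$,
$$
\mathbb P_f\big(|\widehat\gamma-\gamma(f)|>(2+\beta+2\beta u)\sigma_k\big)\le 2Se^{-u^2/2}.
$$

*Proof.* Fix $i,j$, and set $s_{ij}:=\beta\min\{\sigma_i,\sigma_j\}$ and $m_{ij}:=s_{ij}(t_{ij}-1)/2$. For $f\in\mathcal K_i$ and $g\in\mathcal K_j$, the assumption (2) and $t_{ij}\le t(f,g)$ give
$$
(\gamma_i(f)-\sigma_i)-(\gamma_j(g)+\sigma_j)+2m_{ij}\le 2s_{ij}\,t(f,g).
$$
The left-hand side is affine in $(f,g)$. Lemma 1, applied on $\mathcal K_i\times\mathcal K_j$, yields $\phi_{ij}$ with $\varepsilon\|\phi_{ij}\|\le2s_{ij}$ and
$$
\gamma_i(f)-\sigma_i+m_{ij}-\langle\phi_{ij},\Lambda f\rangle\ \le\ \gamma_j(g)+\sigma_j-m_{ij}-\langle\phi_{ij},\Lambda g\rangle. \tag{3}
$$
Let $c_{ij}$ be the supremum of the left-hand side over $f\in\mathcal K_i$. The statistic $T_{ij}:=c_{ij}+Y(\phi_{ij})$ is Gaussian, with standard deviation at most $2s_{ij}$, and it satisfies
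$$
\mathbb E_fT_{ij}\ge\gamma(f)-2\sigma_i+m_{ij}\quad(f\in\mathcal K_i),\qquad
\mathbb E_gT_{ij}\le\gamma(g)+2\sigma_j-m_{ij}\quad(g\in\mathcal K_j).
$$

Now let the truth be $f\in\mathcal K_k$. By (1), outside an event of probability at most $2\sum_je^{-(u+t_{kj}/4)^2/2}\le2Se^{-u^2/2}$, one has for all $j$
$$
T_{kj}\ge\mathbb E_fT_{kj}-2s_{kj}(u+t_{kj}/4),\qquad T_{jk}\le\mathbb E_fT_{jk}+2s_{kj}(u+t_{kj}/4).
$$
The terms in $t_{kj}$ cancel against those in $m_{kj}=m_{jk}$. Since $s_{kj}\le\beta\sigma_k$, it follows that
$$
\gamma(f)-(2+\beta+2\beta u)\sigma_k\le\inf_jT_{kj}\le\widehat\gamma\le\sup_jT_{jk}\le\gamma(f)+(2+\beta+2\beta u)\sigma_k.\qquad∎
$$

The same argument also locates the piece containing $f$.

**Proposition 3.** Assume (1). There is a data-dependent index $\widehat\imath$ such that, for all $k\in I$, $f\in\mathcal K_k$, and $u\ge0$,
$$
\mathbb P_f(t_{k\widehat\imath}>4u+2)\le Se^{-u^2/2}.
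$$

*Proof.* For $i\ne j$, apply Lemma 1 on $\mathcal K_i\times\mathcal K_j$ with $\psi\equiv t_{ij}$ and $r=1/\varepsilon$. This yields an affine statistic $U_{ij}$ of variance at most $1$, whose mean is at least $t_{ij}/2$ on $\mathcal K_i$ and at most $-t_{ij}/2$ on $\mathcal K_j$. One can arrange that $U_{ji}=-U_{ij}$ and $U_{ii}=0$. Put $N_i:=\inf_j(U_{ij}-t_{ij}/4)\le0$, and let $\widehat\imath$ be the first index, in a fixed enumeration, with $N_{\widehat\imath}\ge\sup_iN_i-1$.

With probability at least $1-Se^{-u^2/2}$, one has $U_{kj}\ge t_{kj}/4-u$ for all $j$. Then $N_k\ge-u$, whereas $N_j\le U_{jk}-t_{kj}/4\le u-t_{kj}/2$ for all $j$. Therefore $-u-1\le u-t_{k\widehat\imath}/2$. ∎

### 2.2 Covering the convex functions by convex pieces

From now on, $F=C(\Omega)$ and $H=L_2(\mu)$, so that $t(f,g)=\|f-g\|_{L_2(\mu)}/\varepsilon$. The minimum and the point values are handled together by writing
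$$
\gamma(f)=\min_{\Omega'}\Pi f,
$$
where $\Pi$ is a linear map that preserves convexity:

- for $\gamma=M$, take $\Omega'=\Omega$ and $\Pi f=f$;
- for $\gamma(f)=f(x)$, take $\Omega'=\Omega\cap(2x-\Omega)$ and $\Pi f(y)=\frac12\big(f(y)+f(2x-y)\big)$.

The notation $K_h(a)$, $\rho_h$, $K_h$ applies to $h=\Pi f$ on $\Omega'$. If $z$ is a minimizer of $h$, then convexity gives
$$
z+\theta\,(K_h(a)-z)\subset K_h(\theta a),\qquad 0<\theta\le1. \tag{4}
$$
Thus $|K_h(a)|$ is positive and nondecreasing, while $|K_h(a)|/a^d$ is nonincreasing. In particular, $|K_h(a)|$ is continuous in $a>0$ and $\rho_h$ is well defined.

Ellipsoids are closed and have nonempty interior, and $B$ is the Euclidean unit ball. For an ellipsoid $E$, the symbol $sE$ denotes its dilate about its own center $c_E$. Let $\Delta(E,E')$ be the least $s\ge1$ with $E\subset sE'$ and $E'\subset sE$. Three elementary facts are needed, in which $\lambda\ge1$:

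- **(E1)** If $E\subset sE'$, then $\lambda E\subset\lambda sE'$.
- **(E2)** If $E\subset sE'$ and $|E|\ge|E'|$, then $\Delta(E,E')\le2s^d$.
- **(E3)** If $K_h(a)\subset sE$, then $K_h(\lambda a)\subset2\lambda sE$.

For (E1), write $c_E+\lambda w=\frac{\lambda+1}2(c_E+w)-\frac{\lambda-1}2(c_E-w)$. For (E2), take coordinates in which $E'=B$. The semi-axes of $E$ are at most $s$ and have product at least $1$, so they are at least $s^{1-d}$. Hence $B\subset c_E+2sB\subset 2s^dE$. For (E3), note from (4) that every point of $K_h(\lambda a)$ equals $\lambda y-(\lambda-1)z$ with $y,z\in K_h(a)$.

Fix a maximal family $\mathcal E$ of ellipsoids contained in $\Omega'$ with $\Delta(E,E')>2$ for distinct members. Put $A:=6(4d)^{1+d/2}$ and $\sigma_E:=\varepsilon/\sqrt{|E|}$. For $E\in\mathcal E$, let $\mathcal K_E$ be the set of $f\in\mathcal F$ such that $h=\Pi f$ satisfies
$$
h(y)\le h(y')+\sigma_E\quad(y\in E,\ y'\in\Omega'),\qquad
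h(y)\ge h(c_E)+2\sigma_E\quad(y\in\Omega'\setminus AE).
$$
These constraints are linear in $f$, so $\mathcal K_E$ is convex. They imply
$$
E\subset K_{\Pi f}(\sigma_E)\subset AE\qquad\text{for } f\in\mathcal K_E. \tag{5}
$$

**Lemma 4.**
(i) For every ellipsoid $E$ and every $s\ge1$, at most $Cs^{2d(d+1)}$ members $E'$ of $\mathcal E$ satisfy $\Delta(E,E')\le s$. In particular, $\mathcal E$ is countable.

(ii) For every $f\in\mathcal F$, there is $E_f\in\mathcal E$ such that, with $h=\Pi f$,
$$
f\in\mathcal K_{E_f},\qquad E_f\subset K_h\subset4dE_f,\qquad \rho_h\le\sigma_{E_f}\le(4d)^{d/2}\rho_h.
$$

*Proof.* (i) Take coordinates in which $E=B$. Each $E'$ to be counted has the form $p+QB$, where $|p|\le s$ and $Q$ is symmetric with eigenvalues in $[1/s,s]$. If two of them have parameters with $|p-p'|+\|Q-Q'\|_{\rm op}\le1/s$, then each lies in the double of the other, which is excluded. The parameters are therefore $1/s$-separated in a ball of radius $2s$ of a normed space of dimension at most $d(d+1)$. Comparing volumes gives the bound.

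(ii) By John's theorem [14], there is an ellipsoid $E_0$ with $E_0\subset K_h\subset dE_0$. By maximality, some $E\in\mathcal E$ has $\Delta(E,\frac12E_0)\le2$. Then $E\subset E_0\subset K_h$, and $K_h\subset4dE$ by (E1). The bounds on $\sigma_E$ follow from $\rho_h=\varepsilon/\sqrt{|K_h|}$.

The first constraint defining $\mathcal K_E$ holds because $E\subset K_h$ and $\rho_h\le\sigma_E$. Moreover, (E3) with $\lambda=3(4d)^{d/2}$ gives $K_h(3\sigma_E)\subset AE$. Outside $AE$, one thus has $h>\min h+3\sigma_E\ge h(c_E)+2\sigma_E$, which is the second constraint. ∎

The measure $\mu$ enters only through the following property. It is said to have *resolution* $v\ge0$ if every ellipsoid $D$ with $|D|\ge v$ satisfies
$$
\mu(D)\le2|D|,\qquad\text{and also}\qquad\mu(D)\ge|D|/2\ \text{ when } D\subset\Omega.
$$
Assume this from now on, and put $\kappa:=1/(4\sqrt d)$. The next lemma says that if $f$ is nearly affine on an ellipsoid, then every convex function close to $f$ is controlled from above on a part of the ellipsoid and from below everywhere.

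**Lemma 5.** Let $E\subset\Omega$ be an ellipsoid with $(\kappa/2)^d|E|\ge v$, and let $f,g\in\mathcal F$. Suppose that an affine function $\ell$ satisfies $f\ge\ell$ on $\Omega$ and $f\le\ell+2\sigma_E$ on $E$. Then, with $b:=C(1+t(f,g))\sigma_E$,
$$
g\le\ell+b\ \text{ on }\kappa E,\qquad g\ge\ell-b\ \text{ on }\Omega.
$$

*Proof.* Subtracting $\ell$ from both functions, one may assume that $\ell=0$. An ellipsoid $D\subset\Omega$ with $|D|\ge(\kappa/2)^d|E|$ has $\mu(D)\ge|D|/2$. It therefore contains a point at which
$$
|f-g|\le\eta:=\sqrt2\,(2/\kappa)^{d/2}\,t(f,g)\,\sigma_E .
$$
In coordinates where $E=B$, choose such a point in each of the $2d$ balls $\pm e_k/2+\kappa B\subset E$. Every unit vector has inner product at least $1/(2\sqrt d)-\kappa=\kappa$ with one of these points, so their convex hull contains $\kappa E$. By convexity, $g\le2\sigma_E+\eta$ on $\kappa E$.

Next, given $z\in\Omega$, choose such a point $p$ in the ellipsoid $\{(z+y)/2:y\in\kappa E\}$. Then
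$$
0\le f(p)\le g(p)+\eta\le\tfrac12g(z)+\tfrac12(2\sigma_E+\eta)+\eta,
$$
that is, $g(z)\ge-2\sigma_E-3\eta$. ∎

Let $I$ consist of those $E\in\mathcal E$ with $\mathcal K_E\ne\emptyset$ and $(\kappa/2)^d|E|\ge v$. Call $f$ *resolved* if $|K_{\Pi f}|\ge(8d/\kappa)^dv$. By Lemma 4, a resolved $f$ has $E_f\in I$. When $v=0$, every $f$ is resolved.

**Proposition 6.** For $E,E'\in I$, $f\in\mathcal K_E$, and $g\in\mathcal K_{E'}$, one has
$$
|\gamma(f)-\gamma(g)|\le C\min\{\sigma_E,\sigma_{E'}\}\,(1+t(f,g)),\qquad \Delta(E,E')\le C\,(1+t(f,g))^d.
$$

*Proof.* By symmetry, assume that $|E|\ge|E'|$, so that $\sigma_E\le\sigma_{E'}$. With $b$ as in Lemma 5, the claim is that
$$
\Pi g\le\gamma(f)+b\ \text{ on }\kappa E,\qquad \Pi g\ge\gamma(f)-b\ \text{ on }\Omega'. \tag{6}
$$
For $\gamma=M$, this is Lemma 5 with $\ell\equiv M(f)$.

For $\gamma(f)=f(x)$, let $\ell$ be a supporting affine function of $f$ at $x$. For $y\in E$, the nonnegative numbers $(f-\ell)(y)$ and $(f-\ell)(2x-y)$ add up to $2(\Pi f(y)-f(x))\le2\sigma_E$. Lemma 5 thus applies to both $E$ and its reflection about $x$. Averaging the conclusions and using $\Pi\ell\equiv f(x)$ proves (6).

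From (6), one reads that $|\gamma(g)-\gamma(f)|\le b$, which is the first assertion. One also reads that $\kappa E\subset K_{\Pi g}(2b)$. Since $2b\le C(1+t(f,g))\sigma_{E'}$, the inclusion (5) for $g$ and (E3) give $\kappa E\subset C(1+t(f,g))E'$. The second assertion now follows from (E1) and (E2). ∎

### 2.3 Matching the benchmark

It remains to exhibit alternatives that the data cannot separate from $f$.

**Lemma 7.** There is $c\in(0,1]$ with the following property. Let $f$ be resolved, let $0<\theta\le1$, and put $a:=c\,\theta\rho_{\Pi f}$.

(i) Some $g\in\mathcal F$ satisfies $t(f,g)\le\theta$ and $\gamma(g)=\gamma(f)+a$.

(ii) When $\gamma=M$, every $y\in K_f(a)$ is the unique minimizer of some $g\in\mathcal F$ with $t(f,g)\le\theta$.

*Proof.* Write $\rho=\rho_{\Pi f}$ and $K=K_{\Pi f}$. The function in (i) will be $g=\max\{f,\ell\}$ for an affine $\ell$, chosen so that $w:=g-f$ satisfies, for some $z\in K$,
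$$
0\le w\le(d+2)a,\qquad w=0\ \text{ outside } z+(d+1)(K-z). \tag{7}
$$
This is enough. Indeed, the last set lies in $D=4d(2d+1)E_f$, and $\mu(D)\le2|D|\le C\varepsilon^2/\rho^2$. Hence $t(f,g)\le Ca/\rho\le\theta/2$ for a small enough $c$.

For $\gamma=M$, take $\ell\equiv M(f)+a$, for which (7) is clear. Adding $\delta|\cdot-y|$ to $g$, with a small $\delta>0$, also proves (ii).

For $\gamma(f)=f(x)$, choose $\ell$ to minimize the Lebesgue integral $\int_\Omega(\ell-f)_+^2$ among affine functions with $\ell(x)=f(x)+a$. A minimizer exists because $x$ is an interior point. Differentiating with respect to the slope gives $\int_\Omega w(y)(y-x)\,dy=0$. The function $w$ is concave on the convex body $G:=\{y\in\Omega:\ell(y)\ge f(y)\}$, and it vanishes elsewhere. Therefore
$$
V:=\{(y,s):y\in G,\ |s|\le w(y)\}
$$
is a convex body in $\mathbb R^{d+1}$ with centroid $(x,0)$.

By a theorem of Minkowski [14], a convex body $V_0\subset\mathbb R^{d+1}$ with centroid at the origin satisfies $-V_0\subset(d+1)V_0$. So for each $y\in G$, the point $y':=x-(y-x)/(d+1)$ belongs to $G$. As $x=(y+(d+1)y')/(d+2)$, concavity gives $w(y)\le(d+2)w(x)=(d+2)a$. Moreover, both points $x\pm(y-x)/(d+1)$ belong to $G$, so that $\Pi f\le\Pi\ell=f(x)+a$ at these points. Since $a\le\rho$, they belong to $K$. This proves (7) with $z=x$. ∎

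The main result can now be stated and proved.

**Theorem 8.** Suppose that $\mu$ has resolution $v$.

(i) Let $\gamma$ be the minimum or the evaluation at an interior point. There is an estimator
$$
\widehat\gamma=\sup_{E\in I}\ \inf_{E'\in I}\ \big(c_{EE'}+Y(\phi_{EE'})\big),
$$
with coefficients depending only on $\Omega,\mu,v,\varepsilon,\gamma$, such that every resolved $f\in\mathcal F$ satisfies
$$
\mathbb P_f\big(|\widehat\gamma-\gamma(f)|>C(1+u)\rho_{\Pi f}\big)\le Ce^{-u^2/2},\qquad u\ge0, \tag{8}
$$
as well as
$$
\mathbb E_f|\widehat\gamma-\gamma(f)|\le C\rho_{\Pi f}\le C'r_\flat(\gamma,f).
$$

(ii) There is an estimator $\widehat Z$ such that, for every resolved $f\in\mathcal F$ with a unique minimizer and for every norm on $\mathbb R^d$,
$$
\mathbb E_f\|\widehat Z-Z(f)\|\le C\operatorname{diam}K_f\le C'r_\flat(Z,f).
$$
Here $\Pi$ is the identity, and the diameter and the benchmark refer to the chosen norm.

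*Proof.* By Proposition 6, one has $\Delta(E,E')\le C(1+t_{EE'})^d$. By Lemma 4(i), for each $E\in I$ and $m\ge1$, at most $Cm^{2d^2(d+1)}$ indices $E'$ then satisfy $t_{EE'}\le m$. Hence (1) holds with $S\le C$. This bound does not depend on $\varepsilon$, which is why no logarithm appears.

Condition (2) holds with $\gamma_E(f)=\Pi f(c_E)$ and $\beta=C$, by (5) and Proposition 6. Theorem 2, used with the index $E_f$, gives (8), and integrating over $u$ gives the upper bound in (i).

Likewise, Proposition 3 provides a data-dependent ellipsoid $\widehat E$ for which $\widehat\Delta:=\Delta(\widehat E,E_f)$ satisfies
$$
\mathbb P_f\big(\widehat\Delta>C(1+u)^d\big)\le Ce^{-u^2/2},\qquad u\ge0. \tag{9}
$$
For (ii), let $\widehat Z$ be the center of $\widehat E$. Since $\widehat Z\in\widehat\Delta E_f$, $Z(f)\in4dE_f$, and $E_f\subset K_f$, one has $\|\widehat Z-Z(f)\|\le(\widehat\Delta+4d)\operatorname{diam}K_f$. The upper bound in (ii) follows from (9).

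For the lower bounds, recall that the laws of the data under $f$ and $g$ are at total variation distance at most $t(f,g)/2$. If $t(f,g)\le1$, the triangle inequality shows that any estimator of a quantity $\gamma$ has risk at least $\|\gamma(f)-\gamma(g)\|/4$ at $f$ or at $g$. Lemma 7(i) with $\theta=1$ thus gives $r_\flat(\gamma,f)\ge c\rho_{\Pi f}$. By (4), the set $K_f(a)$ in Lemma 7(ii) contains a point at distance at least $c\operatorname{diam}K_f$ from $Z(f)$. This gives $r_\flat(Z,f)\ge c\operatorname{diam}K_f$. ∎

## 3 Concrete Realizations

This section first explains how the coefficients in Theorem 8 are determined. Two observation models are then spelled out in separate subsections.

### 3.1 Convex programs for the coefficients

In view of (3), one may take $\phi_{EE'}$ to be any solution of the convex program
$$
\underset{\varepsilon\|\phi\|_{L_2(\mu)}\le2s_{EE'}}{\text{minimize}}\quad
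\sup_{f\in\mathcal K_E}\Big(\Pi f(c_E)-\int\phi f\,d\mu\Big)+\sup_{g\in\mathcal K_{E'}}\Big(\int\phi g\,d\mu-\Pi g(c_{E'})\Big).
$$
A solution exists, since the objective is weakly lower semicontinuous on a weakly compact ball. The constant $c_{EE'}$ is the first supremum plus $m_{EE'}-\sigma_E$. None of this involves the data.

When $v>0$, there are finitely many such programs. Indeed, let $D\supset\Omega$ be an ellipsoid with $|D|\le d^d|\Omega|$. In coordinates where $D=B$, each $E\in I$ has semi-axes between $|E|/|D|$ and $1$, so $\Delta(E,D)\le2|D|/v$. By Lemma 4(i), the set $I$ has at most $C(|\Omega|/v)^{2d(d+1)}$ elements. Each $\mathcal K_E$ is still defined by a continuum of constraints, and no claim of numerical efficiency is made.

### 3.2 The white noise model

Lebesgue measure on $\Omega$ has resolution $0$, so Theorem 8 applies to every $f\in\mathcal F$. Confidence sets can be made optimal at every function too.

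**Corollary 9.** Consider the white noise model, let $\gamma$ be as in Theorem 8(i), and let $0<\alpha<1/2$. There are an interval $\widehat J$ and an ellipsoid $\widehat R$ such that, for every $f\in\mathcal F$, each of the events "$\gamma(f)\in\widehat J$" and "$\widehat R$ contains all minimizers of $f$" has probability at least $1-\alpha$, and
$$
\mathbb E_f|\widehat J|\le C_{d,\alpha}\,\rho_{\Pi f},\qquad
\mathbb E_f\operatorname{diam}\widehat R\le C_{d,\alpha}\operatorname{diam}K_f,\qquad
\mathbb E_f|\widehat R|\le C_{d,\alpha}\,|K_f|.
$$
Conversely, any interval and any measurable region with this coverage satisfy the three reverse inequalities at every $f\in\mathcal F$, with a constant $c_{d,\alpha}>0$.

*Proof.* Choose $u$ so that the probability bounds in (8) and (9) add up to at most $\alpha$. Outside the two exceptional events, one has $\widehat\Delta\le C(1+u)^d$ and
$$
|\widehat\gamma-\gamma(f)|\le C(1+u)\widehat\Delta^{d/2}\sigma_{\widehat E},\qquad K_{\Pi f}\subset4d\widehat\Delta\,\widehat E .
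$$
For a large enough $q$ depending on $d$ and $\alpha$, the required coverage therefore holds for
$$
\widehat J=[\widehat\gamma-q\sigma_{\widehat E},\ \widehat\gamma+q\sigma_{\widehat E}]
\qquad\text{and}\qquad \widehat R=q\widehat E,
$$
the latter being built with $\Pi$ equal to the identity. The size bounds follow from (9) and from
$$
\sigma_{\widehat E}\le C\widehat\Delta^{d/2}\rho_{\Pi f},\qquad
\operatorname{diam}\widehat E\le\widehat\Delta\operatorname{diam}K_{\Pi f},\qquad
|\widehat E|\le\widehat\Delta^d|K_{\Pi f}|.
$$

For the converse, apply Lemma 7 with $\theta=1-2\alpha$. For each alternative $g$ found there, the confidence set contains the targets of both $f$ and $g$ with $\mathbb P_f$-probability at least $1-2\alpha-\theta/2=\theta/2$. This bounds the expected length from below. By (4), the set $K_f(a)$ contains a homothetic copy of $K_f$ with ratio $c\theta$. Choosing $y\in K_f(a)$ farthest from a minimizer of $f$ bounds the expected diameter, and integrating over $y\in K_f(a)$ bounds the expected volume. ∎

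**Remark.** The benchmarks themselves have the orders $\rho_{\Pi f}$ and $\operatorname{diam}K_f$. Indeed, with $t=t(f,g)$, Lemma 4 and Proposition 6 give
$$
|\gamma(f)-\gamma(g)|\le C(1+t)\rho_{\Pi f},\qquad \|Z(f)-Z(g)\|\le C(1+t)^d\operatorname{diam}K_f,
$$
while the likelihood ratio test between $f$ and $g$ errs with probability at most $e^{-t^2/8}$.

**Remark.** The identity $\rho_f^2|K_f|=\varepsilon^2$ now extends the uncertainty principle of [4] to all dimensions. At every convex function, the square of the optimal confidence length for the minimum, multiplied by the optimal confidence volume for the minimizer, is of order $\varepsilon^2$.

As an illustration, let $f(y)=|P(y-z)|^p$, where $p\ge1$, $z$ is an interior point, and $P$ is a linear map of rank $k\ge1$. Then $|K_f(a)|$ is of order $a^{k/p}$ as $a\to0$. The minimum is thus estimated at the rate $\varepsilon^{2p/(2p+k)}$, with no knowledge of $P$, $k$, $p$, or $z$.

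### 3.3 Regression with a random design

Consider now the data $y_k=f(x_k)+\tau e_k$, $k=1,\dots,n$, where $n\ge2$ and $\tau>0$ is known. The $x_k$ are uniform on $\Omega$, the $e_k$ are standard Gaussian, and all are independent. Given the design, this is the model of Section 1 with
$$
\mu=\frac{|\Omega|}n\sum_{k=1}^n\delta_{x_k},\qquad
Y(\phi)=\frac{|\Omega|}n\sum_{k=1}^n\phi(x_k)y_k,\qquad
\varepsilon^2=\frac{\tau^2|\Omega|}n .
$$

**Corollary 10.** With probability at least $1-1/n$ over the design, the conclusions of Theorem 8 hold, conditionally on the design, for all $f\in\mathcal F$ with $\rho_{\Pi f}\le c\,\tau/\sqrt{\log n}$.

*Proof.* Ellipsoids are sublevel sets of quadratic polynomials, so they form a class of VC dimension at most $(d+1)(d+2)/2$. Let $\nu$ and $\nu_n$ denote the uniform and empirical distributions. By the relative deviation inequalities of Vapnik and Chervonenkis [3, Theorem 5.1], with probability at least $1-1/n$, all ellipsoids $D$ satisfy
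$$
|\nu_n(D)-\nu(D)|\le\sqrt{\eta\,\max\{\nu_n(D),\nu(D)\}},\qquad \eta:=\frac{C\log n}n .
$$
On this event, $\nu_n(D)\le\max\{2\nu(D),4\eta\}$, and $\nu_n(D)\ge\nu(D)/2$ whenever $\nu(D)\ge4\eta$. Hence $\mu$ has resolution $v=4\eta|\Omega|$. Finally, the identity $|K_{\Pi f}|=\tau^2|\Omega|/(n\rho_{\Pi f}^2)$ shows that the stated condition, with a small enough $c$, makes $f$ resolved. ∎

**Remark.** The condition is mild. If $\max f-\min f\le L$, then (4) gives
$$
\rho_f\le\max\big\{(L^d\tau^2/n)^{1/(d+2)},\ \tau/\sqrt n\big\}.
$$
For the minimum and the minimizer, all such functions are therefore covered once $n$ exceeds a threshold depending only on $d$ and $L/\tau$. The estimators do not use $L$.

## References

[1] L. Birgé. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. *Ann. Inst. H. Poincaré Probab. Statist.* 42, 2006.

[2] A. Bonito, A. Cohen, W. Dahmen, R. DeVore, G. Petrova, and J. W. Siegel. Sampling and reconstruction of convex functions. arXiv:2606.04190, 2026.

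[3] S. Boucheron, O. Bousquet, and G. Lugosi. Theory of classification: a survey of some recent advances. *ESAIM Probab. Stat.* 9, 2005.

[4] T. T. Cai, R. Chen, and Y. Zhu. Estimation and inference for minimizer and minimum of convex functions: optimality, adaptivity and uncertainty principles. *Ann. Statist.* 52, 2024.

[5] T. T. Cai and M. G. Low. On adaptive estimation of linear functionals. *Ann. Statist.* 33, 2005.

[6] T. T. Cai and M. G. Low. A framework for estimation of convex functions. *Statist. Sinica* 25, 2015.

[7] T. T. Cai, M. G. Low, and Y. Xia. Adaptive confidence intervals for regression functions under shape constraints. *Ann. Statist.* 41, 2013.

[8] R. Chen. Optimal estimation and inference for minimizer and minimum of multivariate additive convex functions. Preprint.

[9] P. Datta, S. Mukherjee, and B. Sen. Optimal confidence bands for shape-restricted regression in multidimensions. Preprint, 2024.

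[10] D. L. Donoho. Statistical estimation and optimal recovery. *Ann. Statist.* 22, 1994.

[11] L. Dümbgen. Optimal confidence bands for shape-restricted curves. *Bernoulli* 9, 2003.

[12] S. Foucart. Optimal algorithms for nonlinear estimation with convex models. arXiv preprint, December 2025.

[13] A. Juditsky and A. Nemirovski. Near-optimal recovery of linear and $N$-convex functions on unions of convex sets. *Inf. Inference* 9, 2020.

[14] R. Schneider. *Convex Bodies: The Brunn–Minkowski Theory.* Second edition, Cambridge University Press, 2014.
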